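\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{The optimal $3s$ theorem for nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $H^s$ solutions of nonlinear wave equations in $n\ge3$ space-time variables, we find the exact range of $r$ in which microlocal $H^r$ regularity propagates along null bicharacteristics. It is $r\le 3s-n+3$ for $\square u=f(x,u)$, which gives the sharp form of Beals' $3s$ theorem. We also find the exact ranges, endpoints included, for derivative semilinear, quasilinear and fully nonlinear equations.
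\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be an open region of space-time. We study real, vector valued solutions of
\begin{equation}\label{eq}
g^{ij}(x,u)\p_i\p_ju+q^{ij}(x,u)(\p_iu,\p_ju)+b^j(x,u)\p_ju+f(x,u)=0 .
\end{equation}
Repeated indices are summed and all coefficients are smooth. The $g^{ij}$ are scalars forming a symmetric matrix, Lorentzian along the solution. The $q^{ij}$ are bilinear maps and the $b^j$ are matrices. Wave maps and the Einstein vacuum equations in wave coordinates have this form. So does every scalar second order strictly hyperbolic equation, after differentiation. Our question is how strong the singularities created by the nonlinearity can be.

To make this precise, put $p(x,\xi)=g^{ij}(x,u(x))\xi_i\xi_j$. A null bicharacteristic is an integral curve of the Hamilton field $H_p$ in $\{p=0,\ \xi\ne0\}$. We say $u\in H^r$ at $(x_0,\xi_0)$ if $Qu\in H^r$ for some pseudodifferential operator $Q$ of order zero which is elliptic there. For linear equations, H\"ormander's theorem \cite{Ho} says that this property propagates along null bicharacteristics for every $r$. For a solution $u\in H^s_{\loc}$ of a nonlinear equation, it propagates only up to a threshold depending on $s$.

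Rauch \cite{Ra}, Bony \cite{Bo}, Meyer \cite{Me} and Beals-Reed \cite{BR} proved propagation for $r$ up to about $2s-n/2$. In 1983 Beals \cite{B1} discovered that for semilinear wave equations one can go to about $3s-n$. His example of self-spreading singularities shows that the factor $3$ cannot be increased. The ranges in his work \cite{B1,B2,B3} are $r<3s-n+1$ for nonlinearities $f(x,u)$ and $r<3s-n-2$ for $f(x,u,\p u)$. Further $3s$ theorems were obtained by Liu \cite{Li}, and by Chemin \cite{Ch} for fully nonlinear equations. (We recall the earlier exponents for comparison only and have not rechecked them against the originals. No proof below uses them.) For conormal waves the new singularities are understood precisely, see \cite{SB} and its references. For general $H^s$ solutions, as far as we know, the exact threshold has remained open.

The answer depends on the number of derivatives in the nonlinear terms. We say that \eqref{eq} has \emph{weight} $m=1$ if $q=0$ and $g$ is independent of $u$, and weight $m=0$ if $b$ is also independent of $u$. The general equation has weight $m=2$. We prove the following.

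\begin{theorem}\label{main}
Let $u\in H^s_{\loc}(\Omega)$ solve an equation \eqref{eq} of weight $m$. If $m\le1$, assume $s>n/2$. If $m=2$, assume $s>n/2+1$ and $g(x,u(x))\in C^{1,1}_{\loc}$. Let $\gamma$ be a null bicharacteristic and let
\[
r\le 3s-n+3-m .
\]
If $u\in H^r$ at one point of $\gamma$, then $u\in H^r$ at every point of $\gamma$.
\end{theorem}

The $C^{1,1}$ condition makes the bicharacteristics unique. It is automatic if $s>n/2+2$, or if $g$ is independent of $u$. For scalar equations we obtain

\begin{cor}\label{cor}
The conclusion of Theorem \ref{main} holds for real $H^s_{\loc}$ solutions of the following strictly hyperbolic equations, provided $s>s_0$ and $r\le r_*$.
\[
\begin{array}{llll}
&\text{equation}&s_0&r_*\\ \hline
(a)&g^{ij}(x)\p_i\p_ju+b^j(x)\p_ju=f(x,u)\quad&n/2&3s-n+3\\
(b)&g^{ij}(x)\p_i\p_ju=f(x,u,\p u)&n/2+1\quad&3s-n\\
(c)&\text{equation \eqref{eq}}&n/2+2&3s-n+1\\
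(d)&g^{ij}(x,u,\p u)\p_i\p_ju=f(x,u,\p u)&n/2+3&3s-n-1\\
(e)&F(x,u,\p u,\p^2u)=0&n/2+4&3s-n-3
\end{array}
\]
In (e), hyperbolicity and bicharacteristics refer to the linearization at $u$.
\end{cor}

None of the five exponents can be improved. Write $x=(t,y)$, $\square=\p_t^2-\Delta_y$ and $\p_1=\p/\p y_1$, and consider
\begin{equation}\label{model}
\square u=\p_1^{m-l}\big((\p_1^lu)^3\big),\qquad (m,l)=(0,0),\ (1,1),\ (2,0),\ (2,1),\ (2,2).
\end{equation}
These equations belong to the classes (a)--(e), in this order.

\begin{theorem}\label{sharp}
For each equation \eqref{model}, each $n\ge3$ and each $s>s_0$, there are a solution $u\in H^s_{\loc}((-2,1)\times\R^{n-1})$ and a null bicharacteristic $\gamma$ with the following properties. The solution vanishes near the base point of one point of $\gamma$. At another point of $\gamma$ it is not in $H^r$ for any $r>r_*$.
\end{theorem}

We remark that Theorem \ref{main} gives the range $r\le3s-n+1$ for wave maps, and for vacuum metrics in wave coordinates. Optimality is asserted for each class, not for every equation in it.

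The proof treats a cubic term, paired with a test wave, as an interaction of four waves, and bounds it by two bilinear $L^2$ estimates. Such estimates originate with Klainerman-Machedon \cite{KM}. We prove ours with an interaction functional, following Planchon-Vega \cite{PV}, Ifrim-Tataru \cite{IT} and S.~Wang and Y.~Zhou \cite{WZ1}. For quadratic terms we use Beals' observation that two independent null covectors never have a null sum. It has to be combined with a sharp estimate away from the light cone, Proposition \ref{off}. For constant coefficients that estimate is close to the algebra property of wave-Sobolev spaces in Klainerman-Selberg \cite{KS}. In Theorem \ref{sharp} we isolate one interaction by expanding in several small parameters, as in Kurylev-Lassas-Uhlmann \cite{KLU} and, for derivative nonlinearities, Y.~Wang and T.~Zhou \cite{WZ2}.

Section \ref{sec2} reduces the equation, at each frequency scale, to a polynomial one. Section \ref{sec3} contains two estimates for the linear operator, which we apply to the nonlinear terms in Section \ref{sec4}. Section \ref{sec5} constructs the waves that saturate these estimates. The proofs of the main results are completed in Section \ref{sec6}.

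\section{Frequency decomposition and the polynomial expansion}\label{sec2}

In Sections \ref{sec2}--\ref{sec4}, $u$ is as in Theorem \ref{main} and we work near $0\in\Omega$. Put $m'=\max(m-1,0)$ and $\sigma=s-n/2>m'$. Fix
\[
n/2+m'<s'<s,\qquad 0<2\delta<\min(1/4,\sigma-m'),\qquad\beta=3s+1 .
\]
Since $n\ge3$, we have
\begin{equation}\label{sprime}
m+\tfrac12\le s',\qquad m+2\le2s' .
\end{equation}

Let $\chi$ be a real cutoff with small support, equal to $1$ near $0$. Extend $g(x,u(x))$ from a neighborhood of $\supp\chi$ to a Lorentzian matrix $g(x)\in C^{1,1}(\R^n)$, constant outside a compact set. We may take $g$ smooth if $m\le1$, and $g-g(0)\in H^s$ if $m=2$. Set $P=\p_ig^{ij}\p_j$ and $p=g^{ij}\xi_i\xi_j$. From now on we write $u$ for $\chi u$. The equation and the Sobolev product rules give
\[
u\in H^s(\R^n)\subset C^{m'+2\delta},\qquad Pu\in H^{s-1}(\R^n).
\]
Fix a cutoff $\chi_1$, supported in the interior of $\{\chi=1\}$ and equal to $1$ on a ball $U$ about $0$.

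Let $\la$ be a large real parameter. Implicit constants do not depend on $\la$ or on the summation indices. We write $\|\cdot\|$ for the $L^2(\R^n)$ norm. The symbol $c_\la$ denotes any bounded nonnegative function with $\int^\infty c_\la^2\,d\la/\la<\infty$. We put $\omega(x)=\la^n\langle\la x\rangle^{-N}$, where $N>n$ can be taken as large as needed. The spectrum of a function is the support of its Fourier transform.

Choose an even $\psi\in C_c^\infty([-\frac23,\frac23]^n)$, $\psi\ge0$, with $\sum_{k\in\mathbb Z^n}\psi(\xi-k)=1$. Define
\[
\Pi_k=\psi(D/\la-k),\qquad u_k=\Pi_ku,\qquad w=u-u_0=\sum_{k\ne0}u_k .
\]
We say $v\in L^2$ has \emph{type} $k\ne0$ if its spectrum lies in $\la(k+[-1,1]^n)$. For such $v$ put
\[
\|v\|_k=\|v\|+\la^{-1}|k|^{-2}\|Pv\|,\qquad v^{(\alpha)}=(\la|k|)^{-|\alpha|}\p^\alpha v .
\]
Then
\begin{equation}\label{basic}
\|v\|_{L^\infty}\lesssim\la^{n/2}\|v\|,\quad |(D/\la-k)^\alpha v|+|v^{(\alpha)}|\lesssim\omega*|v|,\quad\|v^{(\alpha)}\|_k\lesssim\|v\|_k .
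\end{equation}
Indeed, on functions of type $k$ these operators are convolutions with kernels bounded by $C\omega$. For the last inequality, note that the commutator of such a convolution with $g$ has norm $O(\la^{-1})$, and that $\|Pv-g^{ij}\p_i\p_jv\|\lesssim\la|k|\|v\|$.

\begin{lemma}\label{envelope}
The numbers $b_k=\la^s\|u_k\|_k$ satisfy $\sum_{k\ne0}|k|^{2s'}b_k^2\le c_\la^2$. In particular $\sum_{k\ne0}|k|^{m'}b_k\le c_\la$.
\end{lemma}
\begin{proof}
By Fubini's theorem, if $h\in H^\tau$ and $\tau'<\tau$, then
\begin{equation}\label{fubini}
\la^{2\tau}\int_{|\xi|\ge\la/20}(|\xi|/\la)^{2\tau'}|\hat h|^2d\xi\le c_\la^2 .
\end{equation}
This handles $\|u_k\|$. Write $g=g'+g''$ with $g'=\psi(4D/\la)g$, and correspondingly $P=P'+P''$. Then
\[
Pu_k=\Pi_kPu+[P',\Pi_k]u+P''u_k-\Pi_kP''u .
\]
For the first term use \eqref{fubini} with $\tau=s-1$ and $\tau'=s'-2$. The next two are bounded in $L^2$ by $C\la|k|^2$ times the $L^2$ norm of $\hat u$ on $\la(k+[-\frac56,\frac56]^n)$, because $g$ is Lipschitz. So \eqref{fubini} applies again. The contribution of the last term to the sum is at most $C\la^2\|g''\p u\|_{H^{s-1}}^2$. If $m\le1$ this is $O(\la^{-\infty})$. If $m=2$, then $H^{s-1}$ is an algebra, and $\la\|g''\|_{H^{s-1}}\le c_\la$ by \eqref{fubini}. The second assertion follows from Cauchy-Schwarz.
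\end{proof}

\begin{lemma}\label{expand}
There are constants $C$ and $J$ such that, on $\R^n$,
\begin{equation}\label{poly}
\mathcal Lw+R=S+\mathcal E,\qquad\mathcal L=G^{ij}\p_i\p_j+B_\la^j\p_j+B_\la ,
\end{equation}
where the terms have the following properties.
\begin{enumerate}
\item $S$ and the coefficients of $\mathcal L$ have spectrum in $\{|\xi|\le C\la\}$, and $\|\mathcal E\|_{H^{-1}}\lesssim\la^{-\beta}$.
\item There are $B^j\in C^{2\delta}$, independent of $\la$, such that in $L^\infty$
\[
G=\chi_1g+O(\la^{-1-2\delta}),\quad B^j_\la=B^j+O(\la^{-2\delta}),\quad B_\la=O(\la^{1-2\delta}).
\]
\item Each component of $R$ is a sum of at most $C$ terms $h\,\p^{\alpha_1}w\cdots\p^{\alpha_j}w$, formed from components of $w$. Here $2\le j\le J$, $\sum|\alpha_i|\le m$, $\|h\|_{L^\infty}\lesssim\la^{m-\sum|\alpha_i|}$, and $h$ has spectrum in $\{|\xi|\le C\la\}$.
\end{enumerate}
\end{lemma}
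\begin{proof}
Multiply \eqref{eq} by $\chi_1$, and let $F(x,u)$ be one of the resulting coefficients. Put $u^\flat=\psi(D/\sqrt\la)u$, so that $\|u-u^\flat\|_{L^\infty}\lesssim\la^{-\sigma/2}$. Expand $F(x,u)$ about $u^\flat$, to an order so high that the Taylor remainder is $O(\la^{-\beta})$.

The derivatives of order $i$ of $(\p_u^\nu F)(x,u^\flat)$ are $O(\la^{i/2})$. So applying $\Pi_0$ changes these functions by $O(\la^{-\infty})$. Substituting $u-u^\flat=(u_0-u^\flat)+w$, we get
\[
F(x,u)=\sum_{|\nu|\le J-2}F_\nu w^\nu+O(\la^{-\beta})\quad\text{in }L^2\cap L^\infty ,
\]
with bounded $F_\nu$ of spectrum in $\{|\xi|\le C\la\}$. Since $\|w\|_{L^\infty}\lesssim\la^{-\sigma}$, we have $F_0=F(x,u)+O(\la^{-\sigma})$. If $F$ is independent of $u$, then only $F_0$ occurs, and the error is $O(\la^{-\infty})$ with all derivatives.

Now write $u=u_0+w$ in the differentiated factors of \eqref{eq}, and sort the terms by their degree in $w$. The errors are multiplied by $1$ or by functions in $L^2$, with one exception. The factor $\p^2u$ is only known to be in $H^{-1}$ when $m\le1$, but then its coefficient is independent of $u$. This gives (1).

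Terms of \eqref{eq} with more than $m$ derivatives are linear, which gives (3). Finally, $\|\p^\alpha u_0\|_{L^\infty}\lesssim\la^{|\alpha|-m'-2\delta}$ for $|\alpha|>m'$, and $\p u_0=\p u+O(\la^{-2\delta})$ when $m=2$. This gives (2).
\end{proof}

Inserting $w=\sum u_k$, we write $R$ as a sum of \emph{products}
\begin{equation}\label{T}
T=\la^mK^mh\,v_1\cdots v_j,\qquad K=\max|k_i|,\quad k_i\ne0,\quad\|h\|_{L^\infty}\lesssim1 .
\end{equation}
Here $v_i$ is a component of $u_{k_i}^{(\alpha_i)}$. The spectrum of $T$ lies within $C\la$ of $\la(k_1+\dots+k_j)$. By \eqref{basic},
\begin{equation}\label{crude}
\|v_i\|_{k_i}\lesssim\la^{-s}b_{k_i},\quad\|v_i\|_{L^\infty}\lesssim\la^{-\sigma}b_{k_i},\quad\|T\|\lesssim\la^{m-s-(j-1)\sigma}K^m\prod b_{k_i}.
\end{equation}
We shall also use that, for nonnegative sequences and $j\ge2$,
\begin{equation}\label{sum}
\sum_{|k_1+\dots+k_j|\le C}K^{2s'}\prod_ib^{(i)}_{k_i}\lesssim\prod_i\Big(\sum_k|k|^{2s'}(b_k^{(i)})^2\Big)^{1/2}.
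\end{equation}
Indeed, the two largest $|k_i|$ are comparable. Apply Cauchy-Schwarz in these two indices, and sum the others in $\ell^1$ using $s'>n/2$.

\section{The bilinear and elliptic estimates}\label{sec3}

In this section we use only that $g$ is real, symmetric, bounded, Lipschitz and uniformly invertible. Lengths and wedge products are Euclidean.

\begin{lemma}\label{bilinear}
There is $C_*$ with the following property. If $v,v'$ are scalar functions of types $k,k'$ and $|k\wedge k'|\ge C_*\max(|k|,|k'|)$, then
\[
\|vv'\|\lesssim\la^{n/2-1}\frac{|k||k'|}{|k\wedge k'|^{1/2}}\|v\|_k\|v'\|_{k'} .
\]
\end{lemma}
\begin{proof}
Let $\mu=\min(|k|,|k'|)\ge C_*$. If $\mu\ge\la$, the fraction is at least $\la$ and \eqref{basic} suffices. So assume $\mu<\la$. Define a density and a current by
\[
e=\omega*|v|^2,\qquad X=\la^{-1}g(x)\,\omega*\operatorname{Im}(\bar v\nabla v),
\]
and define $e',X'$ from $v'$ in the same way. From \eqref{basic}, Cauchy-Schwarz and $\omega*\omega\lesssim\omega$, we get the pointwise bounds
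\[
|v|^2\lesssim e,\qquad X=e\,(g(x)k+O(1)).
\]
Also $e(x)\simeq e(\tilde x)$ when $|x-\tilde x|\le1/\la$.

We have $\operatorname{div}\operatorname{Im}(\bar vg\nabla v)=\operatorname{Im}(\bar vPv)$. The operator $\p_i[g^{ij},\omega*]$ has kernel bounded by $C\omega$, so it is bounded on $L^1$. Hence
\begin{equation}\label{current}
\|\operatorname{div}X\|_{L^1}+\mu\|X\|_{L^1}\lesssim|k|^2\|v\|_k^2 .
\end{equation}

Cover $\R^n$ by balls $B$ of radius $1/\mu$, such that the balls $3B$ have bounded overlap. Fix $B$, with center $x_B$, and put $a=g(x_B)k$, $a'=g(x_B)k'$. On $3B$,
\begin{equation}\label{direction}
X=e\,(a+O(|k|/\mu)),\qquad X'=e'(a'+O(|k'|/\mu)).
\end{equation}
Choose orthonormal coordinates $(t,y,z)\in\R\times\R\times\R^{n-2}$ such that $a,a'$ lie in the $(t,y)$ plane and the $t$ axis makes an angle at most $\pi/4$ with both lines $\R a$, $\R a'$. For large $C_*$, each of the components $X^t$, $X'^t$ has a fixed sign on $3B$.

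Take $0\le\zeta\le1$ supported in $3B$, equal to $1$ on $2B$, with $|\nabla\zeta|\lesssim\mu$. For the rest of this proof, a bar denotes multiplication by $\zeta$ followed by integration in $z$. Put $N_B=\int_{3B}(|\operatorname{div}X|+\mu|X|)$, and define $N'_B$ similarly. Then
\[
\|\p_t\bar X^t+\p_y\bar X^y\|_{L^1(\R^2)}\lesssim N_B,\qquad\sup_t\int|\bar X^t|\,dy\lesssim N_B .
\]
The second bound follows from the first and the fixed sign. Differentiate the compactly supported function
\[
I(t)=\iint_{y<y'}\bar X^t(t,y)\bar X'^t(t,y')\,dy\,dy'
\]
and integrate in $t$. This gives
\[
\Big|\iint(\bar X^t\bar X'^y-\bar X^y\bar X'^t)\,dt\,dy\Big|\lesssim N_BN'_B .
\]
By \eqref{direction}, the integrand equals $\bar e\bar e'(\pm|a\wedge a'|+O(\max(|k|,|k'|)))$, with a constant sign. Since $|a\wedge a'|\gtrsim|k\wedge k'|$, the error is absorbed when $C_*$ is large. On $B$ we have $e'\lesssim\la^{n-2}\bar e'$, because $1/\la<1/\mu$. Therefore
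\[
\int_B|vv'|^2\lesssim\la^{n-2}\iint\bar e\bar e'\lesssim\la^{n-2}|k\wedge k'|^{-1}N_BN'_B .
\]
Summing over $B$ and using \eqref{current} proves the lemma.
\end{proof}

Call a bounded function $W>0$ \emph{$N_0$-temperate} if
\[
W(x)\le N_0W(\tilde x)(1+\la|x-\tilde x|)^{N_0}.
\]
For such $W$, Young's inequality gives $\|W(\omega*|h|)\|\lesssim\|Wh\|$.

\begin{lemma}\label{elliptic}
Let $v$ have type $k\ne0$.
\begin{enumerate}
\item For each $N_0$ there is $A_0$ such that, if $W$ is $N_0$-temperate and $E\subset\{x:|p(x,k)|\ge A_0|k|\}$, then
\[
\|Wv\|\le\la^{-2}|k|^{-1}\|WPv\|_{L^2(E)}+2\|Wv\|_{L^2(E^c)} .
\]
\item There is $A_*$ such that $\|v\|_{L^2(\{|p(x,k)|\ge A_*|k|\})}\lesssim\la^{-1}|k|\,\|v\|_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{basic}, $|Pv+\la^2p(x,k)v|\lesssim\la^2|k|\,\omega*|v|$. Thus
\[
A_0\|Wv\|_{L^2(E)}\le\la^{-2}|k|^{-1}\|WPv\|_{L^2(E)}+C\|Wv\|,
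\]
and it suffices to take $A_0\ge2\max(C,1)$.

(2) We may assume $|k|\le\la$. Put
\[
W=|k|/\la+\min\big(1,(|p(x,k)|/|k|-A_0)_+\big).
\]
This function lies between $|k|/\la$ and $2$ and has Lipschitz constant $O(|k|)$. So it is $N_0$-temperate, with $N_0$ independent of $A_0$. Apply (1) with $E=\{|p(x,k)|\ge A_0|k|\}$, and take $A_*=A_0+1$.
\end{proof}

\section{The nonlinear interaction of high frequencies}\label{sec4}

We first show that $u_k$ gains $\sigma+1$ powers of $\la$ on the set where $k$ is not close to the light cone. Let $U_1\Subset U$ be a ball about $0$.

\begin{prop}\label{off}
There is $A$ such that, with $E_k=\{x\in U_1:|p(x,k)|\ge2A|k|\}$,
\[
\sum_{k\ne0}\|u_k^{(\alpha)}\|^2_{L^2(E_k)}\lesssim\la^{-2(s+\sigma+1)},\qquad|\alpha|\le2 .
\]
\end{prop}
\begin{proof}
Let $\kappa=(\sigma+1)/s$. Since $n\ge3$, we have $\kappa<1$. From $u\in H^s$,
\begin{equation}\label{tail}
\sum_{|k|>\la^\kappa}\|u_k\|^2\lesssim\la^{-2(s+\sigma+1)} .
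\end{equation}
For $0<|k|\le\la^\kappa$ we introduce weights. Take $\chi_2\in C_c^\infty(U;[0,1])$ equal to $1$ on $U_1$, and set
\[
\varphi_k=\chi_2\min\Big(1,\Big(\frac{|p(x,k)|}{A|k|}-1\Big)_+\Big),\qquad W_k=\la^{-\beta(1-\varphi_k)},\qquad D_k=\{\varphi_k>0\}.
\]
Thus $W_k=1$ on $E_k$ and $W_k=\la^{-\beta}$ off $D_k$.

Since $|\nabla\varphi_k|\lesssim\la^\kappa$, the ratio $W_k(x)/W_k(\tilde x)$ is at most $2$ for $|x-\tilde x|\le\la^{-(1+\kappa)/2}$. It is always at most $\la^\beta$. So $W_k$ is $N_0$-temperate with $N_0=2\beta/(1-\kappa)$, for every $A\ge1$. The function $p(x,\xi)/|\xi|$ is Lipschitz in $\xi$, so
\begin{equation}\label{neighbor}
W_k\le\la^{C\beta|k-k'|/A}W_{k'} .
\end{equation}
By \eqref{basic} and \eqref{tail}, it suffices to show that
\[
\Sigma:=\Big(\sum_{0<|k|\le\la^\kappa}\|W_ku_k\|^2\Big)^{1/2}\lesssim\la^{-s-\sigma-1}.
\]

Suppose $D_k\ne\emptyset$. Then $|k|\gtrsim A$. For large $A$ we thus have $\Pi_kS=0$, and $\Pi_k\mathcal Lw$ involves only the $u_{k'}$ with $|k'-k|\le C$. By Lemma \ref{expand}, $|G(\tilde x)-g(x)|\lesssim|x-\tilde x|+\la^{-1}$ for $x\in U$. Writing $\Pi_k$ as a convolution, we find
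\[
|Pu_k-\Pi_k\mathcal Lw|\lesssim\la|k|^2\sum_{|k'-k|\le C}\omega*|u_{k'}|\quad\text{on }U .
\]
Apply Lemma \ref{elliptic}(1) with $E=D_k$, and use \eqref{poly}. We get
\[
\|W_ku_k\|\lesssim\frac{|k|}{\la}\sum_{\substack{|k'-k|\le C\\ k'\neq0}}\|W_ku_{k'}\|+\frac{\|W_k\Pi_kR\|+\|\Pi_k\mathcal E\|}{\la^2|k|}+\la^{-\beta}\|u_k\| .
\]
This is trivially true also when $D_k=\emptyset$. Take the $\ell^2$ norm in $k$. For large $A$, by \eqref{tail} and \eqref{neighbor}, the first term contributes at most $C\la^{-(1-\kappa)/2}\Sigma+C\la^{-s-\sigma-1}$. The multiple of $\Sigma$ is absorbed. The terms with $\mathcal E$ and $\la^{-\beta}$ are negligible.

It remains to estimate the term with $R$. Let $T$ be a product \eqref{T} with $|\sum k_i-k|\le C$, ordered so that $K=|k_1|$. We claim that
\begin{equation}\label{claim}
\la^{-2}|k|^{-1}\|W_kT\|\lesssim\la^{-s-\sigma-1}K^{s'}b_{k_1}\prod_{i\ge2}|k_i|^{m'}b_{k_i}.
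\end{equation}
Since $\|W_k\Pi_kT\|\lesssim\|W_kT\|$, Young's inequality on $\mathbb Z^n$ and Lemma \ref{envelope} then finish the proof.

If $m\le1$, \eqref{claim} follows from \eqref{crude}. It also does if $m=2$ and $j\ge3$, since then $\sigma>1$. Let $m=j=2$, so that $s'\ge5/2$. If $|k_1\wedge k_2|\ge C_*K$, Lemma \ref{bilinear} gives
\[
\|v_1v_2\|\lesssim\la^{-s-\sigma-1}K^{1/2}|k_2|\,b_{k_1}b_{k_2},
\]
which implies \eqref{claim}.

Otherwise $k_2$ is within $C_*$ of the line $\R k_1$, so $k=\tau k_1+O(1)$ with $0\le\tau\le2$. For $x\in D_k$ and large $A$,
\[
\tau^2|p(x,k_1)|\ge A|k|/2\ge A\tau K/4 .
\]
Hence $\tau>0$ and $|p(x,k_1)|\ge AK/8\ge A_*K$ on $D_k$. Lemma \ref{elliptic}(2) gives $\|W_kv_1\|\lesssim\la^{-s-1}Kb_{k_1}$. Estimate $v_2$ in $L^\infty$ and use $K\lesssim|k||k_2|$. This proves \eqref{claim}.
\end{proof}

Now let $|\xi_0|=1$ and $p(0,\xi_0)=0$. Suppose that
\begin{equation}\label{hyp}
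r\le3s-n+3-m,\qquad u\in H^{r-\delta}\text{ at }(0,\xi_0).
\end{equation}
Since $u$ is real, the same regularity holds at $(0,-\xi_0)$. We may assume that $\supp\chi$ was chosen so small that, for some $\eta>0$, the function $\langle\xi\rangle^{r-\delta}\hat u$ is square integrable on
\[
\Gamma=\{\xi:|\xi\wedge\xi_0|\le2\eta|\xi|\}.
\]
For a large number $M$, let $k_0$ be a lattice point nearest to $M\xi_0$, and let $U_2=\{|x|<1/M\}$.

\begin{prop}\label{four}
Assume \eqref{hyp}, and fix $M$ sufficiently large. Then every $\phi$ of type $k_0$ satisfies
\[
|\langle R,\phi\rangle|\le c_\la\la^{1-r}\|\phi\|_{k_0}+C\|\phi\|_{L^2(U_2^c)} .
\]
\end{prop}
\begin{proof}
We choose a large $M_1$, and then $M$ much larger. Call $k\ne0$ \emph{short} if $|k|\le M_1$. If $k$ is not short, call it \emph{regular} when $|k\wedge\xi_0|\le\eta|k|$, and \emph{transversal} otherwise.

For regular $k$ the spectrum of $u_k$ lies in $\Gamma$. There $u$ has $\max(s,r-\delta)$ derivatives in $L^2$, so
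\begin{equation}\label{regular}
\sum_{k\text{ regular}}|k|^{2s}\|u_k\|^2\lesssim\la^{-2(r-\delta)} .
\end{equation}
For transversal $k$ we have $|k\wedge k_0|\ge\eta M|k|/2\ge C_*\max(|k|,|k_0|)$. By Lemma \ref{bilinear}, every $v$ of type $k$ then satisfies
\begin{equation}\label{trans}
\|v\phi\|\lesssim\la^{n/2-1}|k|^{1/2}\|v\|_k\|\phi\|_{k_0}.
\end{equation}
Only products $T$ with
\begin{equation}\label{resonance}
k_1+\dots+k_j=M\xi_0+O(1)
\end{equation}
contribute to $\langle R,\phi\rangle$. The constant here is independent of $M$ and $M_1$. If no index is regular, \eqref{resonance} forces at least two indices to be transversal. So there are three cases.

\emph{Case 1: some index is regular.} Estimate that factor in $L^2$ and the others in $L^\infty$. By \eqref{regular} and \eqref{sum}, the total contribution is at most
\[
C\la^{m-r+\delta-\sigma}\|\phi\|\le C\la^{-\delta}\la^{1-r}\|\phi\| .
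\]

\emph{Case 2: no index is regular and at least three are transversal.} Let $K=|k_1|$, so that $k_1$ is transversal. Taking the wedge product of \eqref{resonance} with $k_1$, we find an index, say $k_2$, with
\[
|k_1\wedge k_2|\ge\eta MK/(2J)>\max(M_1,C_*)K .
\]
In particular $k_2$ is not short. Let $k_3$ be a third transversal index. Apply Lemma \ref{bilinear} to $v_1v_2$, apply \eqref{trans} to $v_3\phi$, and estimate the remaining factors in $L^\infty$. This gives
\[
|\langle T,\phi\rangle|\lesssim\la^{m+n-2-3s}K^{m+2}\prod b_{k_i}\,\|\phi\|_{k_0}.
\]
By \eqref{hyp}, $m+n-2-3s\le1-r$. So \eqref{sprime}, \eqref{sum} and Lemma \ref{envelope} bound the total by $c_\la\la^{1-r}\|\phi\|_{k_0}$.

\emph{Case 3: $k_1,k_2$ are transversal and the other indices are short.} Let $K=|k_1|\ge|k_2|$. Then $k_2=M\xi_0-k_1+O(M_1)$ and $K\ge M/3$. We claim that
\begin{equation}\label{cover}
U_2\subset E_{k_1}\cup E_{k_2}.
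\end{equation}
Suppose $x\in U_2$ lies in neither set. Since $p(x,\xi_0)=O(1/M)$,
\[
p(x,k_2)=p(x,k_1)-2Mg(x)(k_1,\xi_0)+O(M_1K).
\]
Both values of $p$ are at most $2AK$ in modulus. Thus $\theta=k_1/K$ satisfies
\[
|p(0,\theta)|+|g(0)(\theta,\xi_0)|\le C(A+M_1)/M,\qquad|\theta\wedge\xi_0|\ge\eta,
\]
with $C$ independent of $M$. In Lorentzian signature, two orthogonal null covectors are parallel. By compactness of the sphere, these inequalities are incompatible for large $M$. This proves \eqref{cover}.

On $E_{k_1}$ estimate $v_1$ in $L^2(E_{k_1})$, $v_2\phi$ by \eqref{trans}, and the short factors in $L^\infty$. On $E_{k_2}$ exchange the roles of $v_1$ and $v_2$. There are boundedly many short indices, $k_1+k_2$ is bounded, and $m+\frac12\le s'$. So Cauchy-Schwarz, Proposition \ref{off} and Lemma \ref{envelope} give
\[
\sum_T\int_{U_2}|T||\phi|\le c_\la\la^{m}\la^{-s-\sigma-1}\la^{n/2-1-s}\|\phi\|_{k_0}=c_\la\la^{m+n-2-3s}\|\phi\|_{k_0}.
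\]
Finally $\sum_T\|T\|\lesssim\la^{m-s-\sigma}\lesssim1$ by \eqref{crude} and \eqref{sum}. This bounds the integral over $U_2^c$.
\end{proof}

\section{The construction of focusing waves}\label{sec5}

This section concerns the equations \eqref{model} and is independent of Sections \ref{sec2}--\ref{sec4}. Put $d=n-1$, $\Omega=(-2,1)\times\R^d$ and $m'=\max(m-1,0)$. We now write $w=\p_1^lu$, so that
\[
\square w=\p_1^m(w^3).
\]
Here $s$ denotes the regularity of $w$, with $s>n/2$ if $m\le1$ and $s>n/2+2$ if $m=2$.

Take the following vectors in $\R^2\times\{0\}\subset\R^d$:
\[
\eta^0=(1,1),\quad\eta^1=(2,-1),\quad\eta^2=(1,-1),\quad\eta^3=(2,1).
\]
They are pairwise independent, have nonzero first component, and satisfy
\begin{equation}\label{quad}
\eta^0+\eta^1=\eta^2+\eta^3,\qquad|\eta^0|+|\eta^1|=|\eta^2|+|\eta^3| .
\end{equation}
Let $\theta^i=\eta^i/|\eta^i|$. Fix a bounded open set $O\subset\R^d$ which contains $\pm\theta^1,\pm\theta^2,\pm\theta^3$ and whose closure avoids $\pm\theta^0$. Choose even functions $\hat\phi_i\in C_c^\infty(\R^d)$, $\hat\phi_i\ge0$, positive at $\eta^i$ and supported very near $\pm\eta^i$.

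Let $\mathcal B$ be a small open ball about $0$ in the closure of $C_c^\infty(O)^2$ in $H^{s+l}\times H^{s+l-1}$. We use its elements as real Cauchy data for $u$ at $t=-1$. By the classical local theory \cite[Ch.~5]{Ta2}, the solution exists for $-2\le t\le1$ and is small in $CH^{s+l}\cap C^1H^{s+l-1}$. It has finite speed of propagation, and is smooth if the data are. Recovering time derivatives from the equation gives $u\in H^{s+l}_{\loc}(\Omega)$. When $m=2$, $w$ is small in $C^2$.

We shall use the energy estimate
\begin{equation}\label{energy}
\|h\|_{L^\infty L^2}\le C\|(h,\p_th)|_{t=-1}\|_{L^2\times H^{-1}}+C\|\square h-\p_1^m(ch)\|_{L^1H^{-1}} .
\end{equation}
It holds for $c\ge0$, with $C$ depending only on $\|c\|_{C^{m'}}$, and is dual to the usual $H^1\times L^2$ estimate for the transposed operator. It shows that $w$ depends continuously on the data in $L^\infty L^2$. When $m=2$, interpolation gives continuity in $C^1$.

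Consider the null bicharacteristics through the points $(0,(\tau,\eta))$ with $\eta\in\R_+\supp\hat\phi_0$. Let $\mathcal S_u$ be the union of their parts over $\frac14\le t\le\frac12$. This is a compact subset of the cosphere bundle, and it depends continuously on the data. If the supports and $\mathcal B$ are small, these curves cross $t=-1$ outside $\overline O$. Consequently,
\begin{equation}\label{vanish}
\text{every bicharacteristic meeting $\mathcal S_u$ passes over an open set where $u=0$.}
\end{equation}

Fix a solution $\bar u$ with data in $\mathcal B\cap C_c^\infty(O)^2$, and put $\bar w=\p_1^l\bar u$. The linearized operator for $w$, and its transpose, are
\[
Lh=\square h-3\p_1^m(\bar w^2h),\qquad L^th=\square h-3(-1)^m\bar w^2\p_1^mh .
\]
For $i=1,2,3$, let $LV_i=0$, with data $(\phi_i(\la y),0)$ at $t=0$. Let $L^tY=0$, with data $((\p_1^{-m}\phi_0)(\la y),0)$ at $t=0$, and put $V_0=\la^{-m}\p_1^mY$. Let $\zeta(t)$ be a smooth cutoff equal to $1$ for $t\le\frac14$ and to $0$ for $t\ge\frac12$. Integrals and norms below are over $|t|\le1$.

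\begin{lemma}\label{focus}
If $\mathcal B$ is small, there are $c_0,C_0>0$, independent of $\bar u$, such that for $i\ne j$ and $\la\ge\la_0(\bar u)$,
\[
\int\zeta V_0V_1V_2V_3\ge c_0\la^{-n},\qquad\la\|V_iV_j\|_{L^1L^2}+\|V_iV_j\|_{L^1H^1}\le C_0\la^{-d/2}.
\]
\end{lemma}
\begin{proof}
The principal part of $L$ is $C^2$ close to $\square$. So the two eikonal equations with initial value $y\cdot\eta$ have smooth solutions $\varphi_\pm$ for $|t|\le1$, and $\nabla_\eta\varphi_\pm$ differs from $y\pm t\eta/|\eta|$ by at most a small multiple of $|t|$. The parametrix of geometric optics \cite[Ch.~VIII]{Ta1} gives
\begin{equation}\label{lax}
V_i=\sum_\pm\int e^{\sqrt{-1}\la\varphi_\pm(x,\eta)}a_{i,\pm}(x,\la\eta)\hat\phi_i(\eta)\,d\eta+O(\la^{-\infty}),
\end{equation}
with the error measured in any Sobolev norm. The $a_{i,\pm}$ are classical symbols of order zero, with principal part $\frac12(2\pi)^{-d}$ at $t=0$.

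Outside a thin cone about the two lines $y=\pm t\theta^i$, we have $|\nabla_\eta\varphi_\pm|\gtrsim|x|$. All $\eta$ derivatives of $\varphi_\pm$ are $O(|x|)$. Integration by parts shows that the integrals in \eqref{lax}, and their derivatives in $\la x$, are $O(\langle\la x\rangle^{-\infty})$ there. The four cones meet only at $0$.

By dominated convergence, for $i\ne j$ the rescaled product $(V_iV_j)(x/\la)$, extended by zero for $|t|>\la$, tends to $\Phi_i\Phi_j$ in $L^1H^1\cap L^2$. Here
\[
\Phi_i=(2\pi)^{-d}\int e^{\sqrt{-1}y\cdot\eta}\cos\big(t(|\eta|^2+c\eta_1^2)^{1/2}\big)\hat\phi_i(\eta)\,d\eta ,
\]
with $c=3\bar w(0)^2$ if $m=2$ and $c=0$ otherwise. The products $\Phi_i\Phi_j$ are Schwartz functions on $\R^n$, continuous in $c$. This gives the upper bound.

For $c=0$, each $\hat\Phi_i$ is a nonnegative measure on the cone. Hence $\widehat{\Phi_0\Phi_1}$ and $\widehat{\Phi_2\Phi_3}$ are nonnegative. The map $(\eta,\eta')\mapsto(|\eta|+|\eta'|,\eta+\eta')$ is a submersion at independent pairs. By \eqref{quad}, both transforms are therefore positive at one common point. Plancherel's theorem gives $\int\Phi_0\Phi_1\Phi_2\Phi_3>0$, and this persists for small $c$.
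\end{proof}

\begin{prop}\label{unbounded}
Let $Q$ be a pseudodifferential operator of order zero, with kernel compactly supported in $\Omega\times\Omega$, which equals the identity microlocally near $\mathcal S_{\bar u}$. If $\|Qw\|_{H^r}$ is bounded for data in a neighborhood of those of $\bar u$, then $r\le3s-n+3-m$.
\end{prop}
\begin{proof}
Let $F=L^t(\zeta Y)=2\zeta'\p_tY+\zeta''Y$. By the representation \eqref{lax} for $Y$, up to $O(\la^{-\infty})$ the function $F$ has frequencies comparable to $\la$ and is microlocalized on $\mathcal S_{\bar u}$. This set is symmetric under $\xi\mapsto-\xi$. Thus $(I-Q^t)F=O(\la^{-\infty})$ in $L^2$. Since $\|F\|_{L^2}\lesssim\la^{1-d/2}$, all data in the given neighborhood satisfy
\begin{equation}\label{upper}
\Big|\int wF\Big|\lesssim\la^{1-d/2-r}.
\end{equation}

For $i=1,2,3$ we have $V_i=\p_1^l\tilde V_i$. Here $\tilde V_i$ solves the linearization of \eqref{model} at $\bar u$, with data $(\la^{-l}(\p_1^{-l}\phi_i)(\la y),0)$ at $t=0$. Its data at $t=-1$ have norm $O(\la^{s-d/2})$ in $H^{s+l}\times H^{s+l-1}$. They are $O(\la^{-\infty})$ outside a compact subset of $O$. Cut them off inside $O$, multiply by $\varepsilon_i$, and add all three to the data of $\bar u$. We take
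\[
|\varepsilon_i|\le\varepsilon_*:=\la^{d/2-s-\tau},
\]
with $\tau>0$ fixed. The perturbation tends to zero, so \eqref{upper} holds for large $\la$.

The difference $z=w-\bar w$ solves $Lz=\p_1^m(3\bar wz^2+z^3)$. Let $\sum\varepsilon^\nu z_\nu$ be the formal solution whose linear part is $\sum\varepsilon_iV_i$, and whose other coefficients have zero data at $t=-1$. To justify this expansion, use the norms
\[
|h|_N=\la^{d/2}\sum_{|\alpha|\le N}\la^{-|\alpha|}\|\p^\alpha h\|_{L^\infty L^2},\qquad N>d .
\]
They are algebra norms uniformly in $\la$, and $|V_i|_N\lesssim1$. Energy estimates give $|L^{-1}\p_1^mh|_N\lesssim\la^{m'}|h|_{N+1}$. By induction, $|z_\nu|_N\lesssim\la^{m'(|\nu|-1)}$.

Since $\varepsilon_*\la^{m'}\le\la^{-1/2}$, the truncation $\tilde w=\bar w+\sum_{|\nu|\le J}\varepsilon^\nu z_\nu$ is bounded in $C^{m'}$. It solves the equation for $w$ up to $O(\la^{2-J/2})$ in $L^\infty L^2$. Apply \eqref{energy} with $c=w^2+w\tilde w+\tilde w^2$. We get $\|w-\tilde w\|_{L^\infty L^2}\lesssim\la^{2-J/2}$. For large fixed $J$, \eqref{upper} therefore holds for $\tilde w$.

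Now $\int\tilde wF$ is a polynomial of degree at most $J$ in $(\varepsilon_1,\varepsilon_2,\varepsilon_3)/\varepsilon_*$. Its coefficients are bounded by a constant times its maximum on the unit cube. In particular,
\begin{equation}\label{coefficient}
\varepsilon_*^3\Big|\int z_{111}F\Big|\lesssim\la^{1-d/2-r}.
\end{equation}
Integration by parts gives
\[
\int z_{111}F=6(-\la)^m\int\zeta V_0\big(V_1V_2V_3+\bar w(V_1z_{011}+V_2z_{101}+V_3z_{110})\big).
\]
We have $Lz_{110}=6\p_1^m(\bar wV_1V_2)$. By \eqref{energy} and Lemma \ref{focus}, $\|z_{110}\|_{L^\infty L^2}\le C\la^{-d/2}$ for large $\la$, with $C$ independent of $\bar u$. The same holds for $z_{101}$ and $z_{011}$. So the terms containing $\bar w$ contribute at most $C\|\bar w\|_{L^\infty}\la^{-n}$ to the last integral. If $\mathcal B$ is small, Lemma \ref{focus} yields $|\int z_{111}F|\ge c_0\la^{m-n}$.

Comparing powers of $\la$ in \eqref{coefficient} gives $r\le3s-n+3-m+3\tau$. Let $\tau\to0$.
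\end{proof}

\section{Proofs of the main results}\label{sec6}

Write $\Op(a)=a(x,D/\la)$ for $a\in C_c^\infty(T^*\R^n\setminus0)$. We recall the standard description of microlocal regularity by the integral
\begin{equation}\label{criterion}
\int^\infty\la^{2r}\|\Op(a)u\|^2\,\frac{d\la}\la .
\end{equation}
It is finite if $u\in H^r$ on $\supp a$. If it is finite, then $u\in H^r$ wherever $a\ne0$.

\begin{proof}[Proof of Theorem \ref{main}]
The assertion is trivial for $r\le s$, and $\delta$ depends only on $s,n,m$. By induction in steps of $\delta$, we may assume $u\in H^{r-\delta}$ on all of $\gamma$. By connectedness, it suffices to prove propagation of $H^r$ on a short arc about an arbitrary point $(0,\xi_0)$ of $\gamma$. Thus \eqref{hyp} holds. By homogeneity we may replace this point by $(0,M\xi_0)$, and take the arc inside
\[
\mathcal O=U_2\times(k_0+(-1,1)^n).
\]

\emph{Step 1: removing the nonlinear terms.} By Proposition \ref{four} and the Hahn-Banach theorem, there are $F,Z,H\in L^2$ such that $\langle R,\phi\rangle=\langle F+PZ+H,\phi\rangle$ for all $\phi$ of type $k_0$, and
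\[
\|F\|\le c_\la\la^{1-r},\quad\|Z\|\le c_\la\la^{-r},\quad\|H\|\lesssim1,\quad H|_{U_2}=0 .
\]
Let $\tilde u=\sum_{|k-k_0|\le C}u_k$, with $C$ large but independent of $M$. These indices are regular when $M$ is large. Put $v=\tilde u+Z$. By \eqref{regular}, $\|\tilde u\|+\|v\|\lesssim\la^{\delta-r}$.

Let $a\in C_c^\infty(\mathcal O)$ be real and put $\mathcal A=\Op(a)$. The range of $\mathcal A^*$ consists of functions of type $k_0$. Hence $\mathcal Au=\mathcal A\tilde u$, $\mathcal AS=0$ and $\mathcal A\mathcal Lw=\mathcal A\mathcal L\tilde u$. Equation \eqref{poly} gives
\[
\mathcal APv=\mathcal A(P-\mathcal L)\tilde u+\mathcal A(\mathcal E-F-H).
\]
The operator $\mathcal A$ is $O(\la^{-\infty})$ on functions vanishing in $U_2$. By Lemma \ref{expand}(2), the right side is therefore $\mathcal A(\p_ig^{ij}-B^j)\p_j\tilde u$, up to an error of norm $c_\la\la^{1-r}$. Commuting $\mathcal A$ with a $C^{2\delta}$ function costs $O(\la^{-2\delta})$. Commuting it with $D_j/\la$, cut off smoothly to the spectrum of $\tilde u$, costs $O(\la^{-1})$. We conclude that
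\begin{equation}\label{linear}
\|\mathcal APv\|\le C_1\la\|\mathcal Av\|+c_\la\la^{1-r},
\end{equation}
where $C_1$ is independent of $a$, while $c_\la$ may depend on it.

\emph{Step 2: the commutator.} The rest is H\"ormander's positive commutator argument, which we include because $g$ is only $C^{1,1}$. The kernel of $\mathcal A$ is $\la^n\mathcal K(x,\la(x-\tilde x))$, with $\mathcal K$ Schwartz in its second variable. The kernel of $[P,\mathcal A]$ is obtained by applying $P_x-P_{\tilde x}$. Expand $g(\tilde x)$ to first order and $\p g(\tilde x)$ to order zero about $x$. Schur's test gives, in operator norm on $L^2$,
\[
[P,\mathcal A]=\sqrt{-1}\,\la\Op(H_pa)+O(1).
\]
The symbol $H_pa$ is a sum of $C_c^\infty$ symbols multiplied by Lipschitz functions of $x$. Hence $\mathcal A^*\Op(H_pa)=\Op(aH_pa)+O(\la^{-1})$. Since $\langle P\mathcal Av,\mathcal Av\rangle$ is real, \eqref{linear} implies
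\begin{equation}\label{commutator}
|\operatorname{Re}\langle\Op(aH_pa)v,v\rangle|\le(C_1+1)\|\mathcal Av\|^2+c_\la^2\la^{-2r}.
\end{equation}

\emph{Step 3: the choice of $a$.} Shorten the arc so that some coordinate $t$ has $H_pt\ne0$ on it. Let $\rho_0,\rho_1$ be two of its points, at times $t_0,t_1$, with $u\in H^r$ at $\rho_0$. Changing the signs of $t$ and $p$ does not affect \eqref{commutator}. So we may assume $t_0<t_1$ and $H_pt>0$.

Write points of phase space as $(t,z)$, the arc as $z=z(t)$, and $(H_pt)^{-1}H_p=\p_t+X\cdot\p_z$. Let $L_0$ be a Lipschitz constant for $X$ near the arc. For small $\epsilon>0$ choose a smooth $\tilde z(t)$ within $\epsilon^2$ of $z(t)$ in $C^1$. The function
\[
q=\epsilon^{-1}e^{(L_0+1)t}|z-\tilde z(t)|
\]
then satisfies $H_pq\ge0$ where $\frac12\le q\le1$. Set
\[
a=e^{-\Lambda t}\zeta_0(t)\vartheta(q).
\]
Here $\vartheta$ is nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The cutoff $\zeta_0\ge0$ is supported in $(t_0-\epsilon,t_1+\epsilon)$, positive at $t_1$, and nonincreasing for $t\ge t_0$.

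For large $\Lambda$ we have $H_pa\le-(C_1+2)a$ when $t\ge t_0$. The rest of $\supp a$ lies within $O(\epsilon)$ of $\rho_0$. So there is a real $a_0\in C_c^\infty(\mathcal O)$, supported where $u\in H^r$, with
\[
a_0^2-aH_pa-(C_1+2)a^2\ge0 .
\]
Mollify this symbol in $x$ at scale $\la^{-1/4}$. This preserves its sign and changes its quantization by $O(\la^{-1/4})$. By the sharp G\aa rding inequality \cite[Theorem 18.6.7]{Ho}, the real part of the mollified operator is at least $-C\la^{-1/2}$. Since $2\delta<1/4$, we have $\la^{-1/4}\|v\|^2\le c_\la^2\la^{-2r}$. Together with \eqref{commutator}, this gives
\[
\|\mathcal Av\|^2\le\|\Op(a_0)v\|^2+c_\la^2\la^{-2r}.
\]
As $\|Z\|\le c_\la\la^{-r}$, it follows that $\|\Op(a)u\|\le\|\Op(a_0)u\|+c_\la\la^{-r}$. So \eqref{criterion} is finite. Since $a(\rho_1)>0$, we have $u\in H^r$ at $\rho_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
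Cases (a) and (c) are the cases $m=0$ and $m=2$ of Theorem \ref{main}. In the other cases put $\mathbf u=(\p^\alpha u)_{|\alpha|\le l}$, with $l=1$ in (b) and (d), and $l=2$ in (e). In (e), let $g^{ij}$ be the principal coefficients of the linearization.

Differentiating the equation $l$ times gives equations of the form \eqref{eq} for the components with $|\alpha|=l$. For $|\alpha|<l$ we use the identity $g^{ij}\p_i\p_j\mathbf u_\alpha=g^{ij}\p_i\mathbf u_{\alpha+e_j}$. The resulting system has the same bicharacteristics. Its weight is $m=1$ in (b), and $m=2$ in (d) and (e).

We have $\mathbf u\in H^{s-l}_{\loc}$, and $u\in H^r$ at a point exactly when $\mathbf u\in H^{r-l}$ there. Theorem \ref{main} gives propagation for $r\le3s-n+3-m-2l=r_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We use the notation of Section \ref{sec5}, where $u\in H^{s+l}_{\loc}$. Put $r_0=3s-n+3-m$. Choose a countable family of operators $Q$ of order zero, with compactly supported kernels, which has the following property. Given a compact subset of the cosphere bundle of $\Omega$ and a neighborhood of it, some $Q$ is microsupported in the neighborhood and equals the identity near the compact set.

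For such a $Q$, a rational $r>r_0$ and an integer $i$, let $\mathcal F(Q,r,i)\subset\mathcal B$ be the set of data for which
\[
Q=I\text{ microlocally near }\mathcal S_u,\qquad\|Qw\|_{H^r}\le i .
\]
The first condition is open and the second is closed. Data in $C_c^\infty(O)^2$ are dense, so $\mathcal F(Q,r,i)$ has empty interior by Proposition \ref{unbounded}. It is therefore nowhere dense. By Baire's theorem, some data lie in none of these sets.

For the corresponding solution and each $r>r_0$, the points of $\mathcal S_u$ at which $w\notin H^r$ form a nonempty compact set. These sets shrink as $r$ decreases to $r_0$, so they have a common point. At that point $u\notin H^{r+l}$ for every $r>r_0$. By \eqref{vanish}, the bicharacteristic through it passes over an open set where $u=0$. Finally,
\[
r_0+l=3(s+l)-n+3-m-2l
\]
is the exponent $r_*$ for solutions in $H^{s+l}_{\loc}$.
\end{proof}

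\end{document}
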